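\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bz}{\boldsymbol{\zeta}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title[Quantum unique ergodicity on expanding graphs]{Quantum unique ergodicity for the Anderson model on expanding graphs in the regime of spectral delocalization}
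\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a regular expander with $N$ vertices and logarithmic girth be given, and place an i.i.d.\ potential on its vertices. Consider an energy interval in which the Anderson model on the tree is spectrally delocalized; at weak disorder, any compact subinterval of the free band will do. We prove that, with high probability, \emph{every} eigenfunction with energy in this interval equidistributes against a given observable, with an error smaller than any power of $1/\log N$. The graph is deterministic and the disorder does not depend on $N$. Without disorder the statement is false. The same conclusion follows for equilateral quantum graphs with weak random coupling constants.
\end{abstract}

\maketitle

\section{Introduction}

Quantum ergodicity asserts that most eigenfunctions of a chaotic system equidistribute. Quantum \emph{unique} ergodicity, conjectured by Rudnick and Sarnak \cite{RS} in negative curvature, asserts that there are no exceptions. This paper is about the second property on large graphs, which have served as models of quantum chaos since the work of Kottos and Smilansky \cite{KS}.

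The first property is by now well understood. Anantharaman and Le Masson \cite{ALM} proved it for regular expanders with few short cycles. Anantharaman and Sabri \cite{AS1,AS2} treated Schr\"odinger operators whose limiting tree has well-controlled absolutely continuous spectrum, in particular the Anderson model. Anantharaman, Ingremeau, Sabri and Winn \cite{AISW} did the same for quantum graphs, and Bordenave, Letrouit and Sabri \cite{BLS} considered limits other than trees. These theorems follow a wave only for as long as it cannot tell the graph from its limit, that is, for times $O(\log N)$. Accordingly they leave room for $o(N)$ exceptional eigenfunctions, and their rates are at best logarithmic.

Exceptional eigenfunctions do exist. Alon, Ganguly and Srivastava \cite{AGS} built nearly Ramanujan graphs of logarithmic girth with eigenfunctions supported on $N^{\alpha}$ vertices, $\alpha<1$, at a dense set of energies in the bulk. Kamber and Kaufman \cite{KK} found an eigenfunction of small support on arithmetic Ramanujan graphs.

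Much more is known when the graph itself is random. Quantum unique ergodicity for random regular graphs goes back to Bauerschmidt, Huang and Yau \cite{BHY}; see also \cite{HY,HHW}, and \cite{LL,OAI} for the Anderson model on such graphs. These results say nothing about a prescribed graph. For lattice Anderson models at weak disorder we refer to \cite{BDH,Lat}, and for random perturbations in negative curvature to \cite{IV}.

We show that, for the Anderson model, spectral delocalization on the tree implies quantum unique ergodicity on \emph{every} regular expander of logarithmic girth. Given $a:V\to[-1,1]$, with high probability
\begin{equation}\label{e:intro}
\max_{\lambda_j\in I}\Big|\sum_{v\in V}a(v)|\psi_j(v)|^2-\frac1N\sum_{v\in V}a(v)\Big|\le(\log N)^{-M},
\end{equation}
where $M$ is arbitrary. The Ces\`aro mean of \cite{AS1,AISW} is thus replaced by a maximum. In particular, an arbitrarily weak fixed disorder removes all the bulk scars of \cite{AGS,KK}.

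The proof has four steps.
\begin{enumerate}[(1)]
\item A wave which crosses a disordered annulus loses its phase, so its average over the potential in the annulus is very small. We prove this in Section~\ref{s:paths} by an exact expansion in self-avoiding paths, in which each path is averaged over its own potentials.
\item In Section~\ref{s:local} we control the Green function at distance $(\log N)^{-A}$ from the real axis, for any $A$. This corresponds to times much longer than the diameter. The fluctuation of an off-diagonal entry is bounded by a product of two $\ell^4$ norms. By analytic interpolation, each of these is at most about the square root of the off-diagonal entries at a slightly larger distance from the axis. One can therefore move towards the axis almost without loss. Section~\ref{s:words} extends the result to products of resolvents.
\item These products satisfy linear equations governed by the non-backtracking transfer operators of \cite{AS2,AISW}. In Section~\ref{s:gap} we invert the operators in the supremum norm, using expansion. It follows that the wave emitted from each single vertex equidistributes.
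\item In Section~\ref{s:end} we pass from point sources to all eigenfunctions. We freeze the leading digits of the potential and apply a matrix concentration inequality to the remaining ones.
\end{enumerate}
The path expansion in (1) is classical \cite{Fe}. The use of $\ell^p$ bounds to obtain concentration of resolvent entries, and of matrix concentration for the Anderson model, is due to Black, Drogin and Hern\'andez on $\mathbb Z^d$; see \cite{BDH,He}. Appendix~\ref{s:tree} contains the estimates we need on the infinite tree.

\section{Main results}

\subsection{The model}
Let $\cG_N$ be a simple $d$-regular graph with vertex set $V$, where $|V|=N$ and $d=q+1\ge3$ is fixed. Its adjacency matrix is $\cA$ and its set of oriented edges is $B$. An oriented edge $b$ goes from $o_b$ to $t_b$, and $\hat b$ is its reverse. We study
\[
H=\cA+W ,
\]
where $(W_v)_{v\in V}$ are i.i.d.\ with a law $\nu$ that does not depend on $N$. We make four assumptions.

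\medskip\noindent\textbf{(Data)} The support of $\nu$ is a compact interval, on which $\nu$ has a density bounded above and below by positive constants.

\medskip\noindent\textbf{(EXP)} The second largest eigenvalue of $\cA/d$ is at most $1-\beta$, for a fixed $\beta>0$.

\medskip\noindent\textbf{(Girth)} The girth of $\cG_N$ is at least $c_0\log N$, for a fixed $c_0>0$.

\medskip
Bipartite graphs are allowed. To state the spectral assumption, let $\hat\zeta(z)$ be the diagonal Green function, at the root, of the same model on the rooted $q$-ary tree.

\medskip\noindent\textbf{(Green)} There are a bounded open interval $I_1$ and $t>0$ such that
\[
\PP\big(\Im\hat\zeta(z)<t\big)\le\frac1{10q}\qquad\text{for all }z\in I_1+i(0,1].
\]

By Markov's inequality this follows from a uniform bound on any one inverse moment of $\Im\hat\zeta$. By Lemma~\ref{l:tail} it is equivalent to the hypothesis of the same name in \cite{AS1}. It does not require the disorder to be weak.

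\subsection{Main result}
Fix a compact interval $I\subset I_1$.

\begin{thm}\label{t:main}
Assume \emph{\textbf{(Data)}}, \emph{\textbf{(EXP)}}, \emph{\textbf{(Girth)}} and \emph{\textbf{(Green)}}. Let $M,D>0$ and let $N$ be large enough. For any deterministic $a:V\to[-1,1]$, with probability at least $1-N^{-D}$, every normalized eigenfunction $\psi$ of $H$ with eigenvalue in $I$ satisfies
\[
\Big|\sum_{v\in V}a(v)|\psi(v)|^2-\frac1N\sum_{v\in V}a(v)\Big|\le(\log N)^{-M}.
\]
\end{thm}

\begin{rem}
A union bound allows polynomially many observables at once. Taking point masses gives $\|\psi\|_\infty\le(\log N)^{-M}$ for all these eigenfunctions and any $M$. The deterministic bound for $\cA$ is $O((\log N)^{-1/2})$ \cite{BLM}.

The observable may not depend on $W$. The theorem does not give the polynomial rate that one expects, nor a participation ratio of order $N$. Also, \textbf{(Girth)} is stronger than the Benjamini--Schramm condition used in \cite{AS1,AISW}.
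\end{rem}

\subsubsection*{Nearest-neighbour observables and quasimodes}
By an \emph{observable} we now mean a deterministic real symmetric matrix $a$ with entries in $[-1,1]$, such that $a(u,v)=0$ when $\dist(u,v)>1$. Write $a_v=a(v,v)$ and $a_b=a(o_b,t_b)$. We call $a$ \emph{centred} if $\sum_va_v=\sum_ba_b=0$.

\begin{thm}\label{t:quasi}
Under the same assumptions, for every $M>0$ there is $M'>0$ with the following property. Let $D>0$, let $N$ be large enough, let $a$ be a centred observable and let $\lambda\in I$. With probability at least $1-N^{-D}$, every unit vector $\psi$ with $\|(H-\lambda)\psi\|\le(\log N)^{-M'}$ satisfies
\[
|\langle\psi,a\psi\rangle|\le(\log N)^{-M}.
\]
\end{thm}

Besides $M$ and $D$, the exponent $M'$ and the threshold for $N$ depend only on $d,\beta,c_0,t$, on the bounds in \textbf{(Data)}, on $\sup_{I_1}|\lambda|$ and on $\dist(I,\partial I_1)$. Theorem~\ref{t:main} follows by centring $a$ and taking a union bound over a $(\log N)^{-M'}$-net of $I$.

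\subsection{Examples}

\subsubsection{Weak disorder}
Let $\overline{I_1}\subset(-2\sqrt q,2\sqrt q)$ and replace $W$ by $\epsilon W$. Then \textbf{(Green)} holds, with one value of $t$, for all sufficiently small $|\epsilon|$. This goes back to Klein \cite{Kl}, and Proposition~\ref{p:weak} gives a short proof. Theorem~\ref{t:main} therefore holds unconditionally at any small fixed $\epsilon\ne0$. It applies for instance to the graphs of Lubotzky, Phillips and Sarnak \cite{LPS}, and to those of \cite{AGS,KK}.

\subsubsection{Random quantum graphs}
Identify each edge of $\cG_N$ with $[0,1]$ and let $-\Psi''+U\Psi$ act on it, where $U$ is real, continuous and $U(x)=U(1-x)$. At each vertex impose continuity and $\sum_{o_b=v}\Psi_b'(0)=\epsilon W_v\Psi(v)$. Let $C_\lambda,S_\lambda$ solve $-u''+Uu=\lambda u$ with $(u(0),u'(0))=(1,0)$ and $(0,1)$ respectively. For a function $f=(f_b)$ on the metric graph, let $\bar f$ be the function equal to $|B|^{-1}\sum_bf_b$ on every edge.

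\begin{cor}
Assume \emph{\textbf{(Data)}}, \emph{\textbf{(EXP)}} and \emph{\textbf{(Girth)}}. Let $J$ be a compact interval on which $d\,|C_\lambda(1)|<2\sqrt q$, and fix a sufficiently small $\epsilon\ne0$. Let $M,D>0$ and let $N$ be large enough. For any deterministic real $f$ with $\|f\|_\infty\le1$, with probability at least $1-N^{-D}$, every normalized eigenfunction $\Psi$ with eigenvalue in $J$ satisfies
\[
\Big|\int(f-\bar f)|\Psi|^2\Big|\le(\log N)^{-M}.
\]
In particular, the mass of $\Psi$ on a given set of edges is the proportion of edges in that set, up to this error.
\end{cor}

\begin{proof}
By symmetry $S'_\lambda(1)=C_\lambda(1)$. Since $|C_\lambda(1)|<1$, the Wronskian identity gives $S_\lambda(1)\ne0$ on $J$. With $\psi=\Psi|_V$ we have
\[
\Psi_b(x)=\frac{S_\lambda(1-x)\psi(o_b)+S_\lambda(x)\psi(t_b)}{S_\lambda(1)},\qquad
(\cA-\epsilon S_\lambda(1)W)\psi=d\,C_\lambda(1)\psi .
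\]
Hence $\|\psi\|\asymp1$ and $\int(f-\bar f)|\Psi|^2=\langle\psi,a^\lambda\psi\rangle$. Here $a^\lambda$ is a bounded multiple of an observable, Lipschitz in $\lambda$, and it is centred because $\sum_b(f_b-\bar f)=0$. Apply Theorem~\ref{t:quasi} to the potential $-\epsilon S_\lambda(1)W$ at energy $d\,C_\lambda(1)$, for $\lambda$ in a $(\log N)^{-M'-1}$-net of $J$. Its hypotheses hold uniformly by Proposition~\ref{p:weak}.
\end{proof}

\section{Preliminary constructions and notation}

\subsection{Notation for the remainders}
Put $L=\log N$ and fix $A>0$. Unless stated otherwise, $z=\lambda+i\eta$ with $\lambda\in I_1$ and $L^{-A}\le\eta\le1$, and $N$ is large. We distinguish two kinds of losses. Constants $c,C$, and hence factors $L^C$, are \emph{independent of $A$}. The implied constants in $L^{O(1)}$ and $L^{O(L)}$ may depend on $A$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-\exp(-L^{1+\alpha})$ for some $\alpha>0$. A quantity is \emph{negligible} if, for every $\varepsilon>0$, its modulus is at most $\exp(-L^{1-\varepsilon})$ w.o.p. We write $\approx$ for equality up to a negligible term. These notions are stable under union bounds over $N^C$ events. Our quantities are $L^{O(1)}$-Lipschitz in $z$, so estimates proved for each $z$ hold for all $z$ at once by using an $N^{-1}$-net.

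For $Y\subset V$, the symbols $\E_Y$ and $\PP_Y$ denote integration over $(W_v)_{v\in Y}$ only.

\subsection{Green functions}
Let $G=(H-z)^{-1}$. For $S\subset V$, let $G^S$ be the resolvent of the restriction of $H$ to $V\setminus S$, extended by zero. If $T$ is disjoint from $S$, the Schur complement formulas read
\begin{gather}
G^{S\cup T}=G^S-G^S1_T(G^S_{TT})^{-1}1_TG^S,\label{e:del}\\
(G^S_{TT})^{-1}=(H-z-\cA G^{S\cup T}\cA)_{TT},\qquad
(G^Sy)|_T=G^S_{TT}\,(y-\cA G^{S\cup T}y)|_T .\label{e:schur}
\end{gather}
In particular $\|G^S\|$ and $\|(G^S_{TT})^{-1}\|$ are $O(\eta^{-1})$. Also $\Im G^S(v,v)=\eta\|G^S\delta_v\|^2\ge c\eta$ for $v\notin S$. If $G'$ is obtained by adding $s$ to $W_v$, then
\begin{equation}\label{e:rank}
G-G'=\theta\,G\delta_v\delta_v^*G,\qquad \theta=\frac{s}{1+sG(v,v)}=s\big(1-sG'(v,v)\big),
\end{equation}
and likewise for $G^S$. For $b=(p,o)\in B$ we set $\zeta_b=G^p(o,o)$.

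\subsection{Cones and auxiliary trees}
Let $r=\lfloor c_1L\rfloor$, with $c_1$ so small that the girth is at least $10r$ and $d^{10r}\le N$. For $b=(p,o)$, the \emph{cone} $\cC_b(n)$ is the ball of radius $n$ about $o$ in $\cG_N\setminus\{p\}$. For $n\le3r$ it is a $q$-ary tree with root $o$.

Extend each $\cC_b(3r)$ to an infinite $q$-ary tree $\mathbb T_b$, using fresh independent potentials on the new vertices. Let $\hat G_b$ be its resolvent and $\hat\zeta_b=\hat G_b(o,o)$. Each $\hat\zeta_b$ has the law of $\hat\zeta$, and edges with disjoint cones give independent variables. Put $\gamma(\zeta)=(1+|\zeta|^2)/\Im\zeta$, which dominates both $|\zeta|$ and $1/\Im\zeta$. By Lemma~\ref{l:tail} there is $\kappa>0$ such that
\begin{equation}\label{e:tail}
\PP\big(\gamma(\hat\zeta)>s\big)\le Ce^{-cs^\kappa}\qquad(s>0).
\end{equation}

The three quantities to be controlled are
\[
\Lambda=\max_{b=(p,o)}\ \max_{x\notin\cC_b(3r)}|G^p(o,x)|,\qquad
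\Delta=\max_b|\zeta_b-\hat\zeta_b|,\qquad
\Theta=\max_{\dist(u,v)\ge r}|G(u,v)| .
\]

\begin{lem}\label{l:del}
Let $S$ span a subtree of diameter at most $4r$, and let $u\notin S$ be adjacent to $p\in S$. For any vector $y$,
\[
|(G^Sy)(u)-(G^py)(u)|\le L^{O(1)}|S|\Lambda\|y\| .
\]
If $u'\notin S$ is also adjacent to $S$, then $|G^S(u,u')-\zeta_{(p,u)}1_{u=u'}|\le L^{O(1)}|S|\Lambda$.
\end{lem}

\begin{proof}
Because of the girth, $\cC_{(p,u)}(3r)$ contains no point of $S$, and no neighbour of $S$ other than $u$. Apply \eqref{e:del} to $G^p$ with $T=S\setminus\{p\}$, and then take $y=\delta_{u'}$.
\end{proof}

\subsection{A concentration inequality}
Let $\osc_vF$ be the largest change of $F$ when only $W_v$ varies.

\begin{lem}\label{l:conc}
Let $Q=\sum_{v\in Y}(\osc_vF)^2$, and suppose that $Q\le L^{O(1)}$ always. For every $s>0$,
\[
\PP\big(|F-\E_YF|>L^3s\big)\le2e^{-L^2}+L^{O(1)}s^{-2}\,\PP(Q>s^2).
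\]
\end{lem}

\begin{proof}
Reveal the variables outside $Y$, and then those in $Y$ one at a time. The martingale increment at $v$ is at most $c_v=\E[\osc_vF\mid\mathcal F_{v-}]$ in modulus. We have $\sum c_v^2\le S_1+S_2$, where
\[
S_1=\sum_v\E[(\osc_vF)^21_{Q\le s^2}\mid\mathcal F_{v-}],\qquad S_2=\sum_v\E[(\osc_vF)^21_{Q>s^2}\mid\mathcal F_{v-}].
\]
The dual form of Doob's inequality states that $\|\sum\E[f_v\mid\mathcal F_{v-}]\|_p\le p\|\sum f_v\|_p$ for $f_v\ge0$. With $p=L^2$ it gives $\PP(S_1>eL^2s^2)\le e^{-L^2}$. Markov's inequality bounds $\PP(S_2>s^2)$ by the last term in the statement. On $\{\sum c_v^2\le4L^2s^2\}$, use Azuma's inequality with predictable bounds.
\end{proof}

\section{Averaging along paths}\label{s:paths}

Fix a small $\varepsilon>0$ and an integer $\ell\in[L^{1-\varepsilon},r]$. Put $K=L^{4\varepsilon/\kappa}$; we assume $K\le L^{1/10}$.

\subsection{One path}
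A \emph{chain} is an $n\times n$ tridiagonal matrix $J_0$, $n\le4r$, with off-diagonal entries $1$ and diagonal entries $W_j-\Sigma_j$. The $\Sigma_j$ are fixed numbers with $\Im\Sigma_j\ge\eta$. The site $j$ is \emph{good} if $\Im\Sigma_j\ge K^{-1}$ and $|\Sigma_j|\le K$. A \emph{perturbed chain} is a matrix $J=J_0+\cE$, where $\cE$ is fixed and $\|\cE\|\le e^{-\sqrt L}$.

\begin{lem}\label{l:chain}
Let $Y$ be an interval of $\ell$ sites.
\begin{enumerate}[\rm(a)]
\item If all but $\ell/10$ sites of $Y$ are good, then $|J_0^{-1}(1,n)|\le\eta^{-1}e^{-\ell K^{-3}}$.
\item Let $J,J'$ be perturbed chains with the same $W_j$, and suppose all but $\ell/10$ sites of $Y$ are good for both. For $F=1/\det J$ and for $F=1/(\det J\det J')$,
\[
|\E_YF|\le Ce^{-\ell K^{-C}}\,\E_Y|F| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $g_{n+1}=0$ and $g_j=(W_j-\Sigma_j-g_{j+1})^{-1}$. Then $|J_0^{-1}(1,n)|=\prod|g_j|$ and
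\[
|g_j|^2=\frac{\Im g_j}{\Im\Sigma_j+\Im g_{j+1}} .
\]
If $j$ and $j+1$ are good, then $|g_{j+1}|\le K$, so the denominator is at least $(1+K^{-2})\Im g_{j+1}$. With $m$ such pairs, the product telescopes to
\begin{equation}\label{e:decay}
|J_0^{-1}(1,n)|\le\eta^{-1}(1+K^{-2})^{-m/2}.
\end{equation}
Here $m\ge\ell/2$, which proves (a).

(b) At least $\ell/2$ sites of $Y$ are centres of three consecutive sites that are good for both chains. Let $X$ consist of every $\lceil K^4\rceil$-th centre, so that $|X|\ge\ell K^{-5}$. We freeze the potentials outside $X$.

The Schur complement of $J_0$ on $X$ has diagonal entries $W_j-\sigma_j$. Each $\sigma_j$ is the sum of $\Sigma_j$ and two diagonal Green functions at the good sites $j\pm1$. Thus $\Im\sigma_j\ge K^{-1}$ and $|\sigma_j|\le3K$. By \eqref{e:decay}, the off-diagonal entries are at most $\eta^{-1}e^{-K^2/4}$. Adding $\cE$ changes the Schur complement by at most $L^{O(1)}e^{-\sqrt L}$. Hence, with $t_j=(W_j-\sigma_j)^{-1}$,
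\[
\frac1{\det J}=\alpha\,\Phi(t)\prod_{j\in X}t_j,\qquad\Phi(t)=\frac1{\det(1+\diag(t)\mathcal K)},
\]
where $\alpha$, $\sigma_j$ and $\mathcal K$ do not depend on $W|_X$, and $\|\mathcal K\|\le e^{-K}$. On the polydisc $|t_j|\le e^{K/2}$ the function $\Phi$ is holomorphic and $|\log\Phi|\le1/2$. The same holds for $J'$.

Let $f_j=t_j$ or $f_j=t_jt'_j$, according to the choice of $F$, and let $\alpha_F$ be the corresponding constant. We have $(4K)^{-1}\le|t_j|,|t_j'|\le K$. Expand $\Phi$ or $\Phi\Phi'$ in a Taylor series, and use Cauchy's estimates and independence. This gives
\[
|\E_XF|\le e|\alpha_F|\prod_{j\in X}\big(|\E f_j|+e^{-K/3}\big),\qquad
\E_X|F|\ge e^{-1}|\alpha_F|\prod_{j\in X}\E|f_j| .
\]
The argument of $t_j$ lies in $[cK^{-2},\pi-cK^{-2}]$, and its derivative in $W_j$ is $-\Im t_j\le-cK^{-3}$. The same is true of $t_j'$. So, if $\tilde f_j$ is an independent copy of $f_j$, the angle $\vartheta$ between them is at least $cK^{-3}$ with probability at least $c$. Since
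\[
(\E|f_j|)^2-|\E f_j|^2=\E\,|f_j||\tilde f_j|(1-\cos\vartheta),
\]
we get $|\E f_j|\le(1-K^{-C})\E|f_j|$, and (b) follows.
\end{proof}

\subsection{Good paths}
Consider a path with $\ell$ vertices in $\cG_N$. Call one of its inner vertices \emph{bad} if $\gamma(\hat\zeta_b)>K^{1/2}$ for one of the $q-1$ edges $b$ that leave the path there. For a descending path in the first $3r$ generations of some $\mathbb T_b$, make the same definition with the Green functions of the side subtrees in $\mathbb T_b$.

In both cases the vertices of a path are bad independently of each other. By \eqref{e:tail}, the probability that more than $\ell/25$ are bad is at most $2^\ell(Ce^{-cL^{2\varepsilon}})^{\ell/25}$. Let $\Omega=\Omega(z,\ell)$ be the event that this happens for none of these paths, and that $\Lambda+\Delta\le\exp(-L^{2/3})$. There are at most $N^C$ paths, so
\begin{equation}\label{e:Omega}
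\PP(\Omega^c)\le\exp(-cL^{1+\varepsilon})+\PP\big(\Lambda+\Delta>\exp(-L^{2/3})\big).
\end{equation}

Let $P$ be a path with at most $3r+2$ vertices. By \eqref{e:schur} and Lemma~\ref{l:del}, the matrix $(G_{PP})^{-1}$ is within $L^{O(1)}\Lambda$ of the chain with
\[
\Sigma_j=z+\sum_{b\text{ leaving }P\text{ at }j}\zeta_b .
\]
The same holds for $(G^p_{PP})^{-1}$ when $P$ descends from the root of $\cC_{(p,o)}$, with the edge towards $p$ omitted. On $\Omega$, an inner vertex which is not bad is a good site of this chain. In $\mathbb T_b$, the corresponding matrix is exactly a chain.

\subsection{Summing over paths}
Put $\rho=\exp(-L^{1-C_*\varepsilon})$, where $C_*\ge1$ is a sufficiently large constant and $\varepsilon$ is small compared with $1/C_*$.

\begin{prp}\label{p:mean}
Let $b=(p,o)$ and let $Y$ consist of the generations $\ell,\dots,2\ell-1$ of its cone.
\begin{enumerate}[\rm(a)]
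\item On $\Omega$ we have $|G^p(o,v)|\le\rho+L^{O(1)}\Lambda$ and $|\hat G_b(o,v)|\le\rho$ for $v\in Y$. Moreover $\Theta\le\rho+L^{O(1)}\Lambda$.
\item Let $y$ be a random vector which does not depend on $W|_Y$, vanishes on $\cC_b(2\ell)$, and satisfies $\|y\|\le L^{O(1)}$. Then
\[
|\E_Y(G^py)(o)|\le\rho+L^{O(L)}\PP_Y(\Omega^c).
\]
\item We have $|\E_Y(\zeta_b-\hat\zeta_b)|\le\rho+L^{O(1)}\E_Y\Lambda+L^{O(L)}\PP_Y(\Omega^c)$.
\end{enumerate}
\end{prp}

\begin{proof}
(a) For two points at distance between $\ell$ and $3r+1$, apply Lemma~\ref{l:chain}(a) to the path joining them. At larger distances use $G(u,v)=-G(u,u)\sum_{o\sim u}G^u(o,v)$.

\smallskip
\textbf{Step 1: The expansion.}
For $v$ in the cone, let $[v]$ consist of $p$ and the strict ancestors of $v$. Write $u\prec v$ if $u$ is a strict ancestor of $v$ in the cone, and let $V_n$ be the $n$-th generation. Put
\[
g_v=G^{[v]}(v,v),\qquad w(v)=\prod_{u\prec v}(-g_u),\qquad\xi(v)=(G^{[v]}y)(v).
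\]
If $y(v)=0$, then \eqref{e:schur} gives $\xi(v)=-g_v\sum_u\xi(u)$, the sum being over the children of $v$. Therefore
\begin{equation}\label{e:saw}
(G^py)(o)=\sum_{v\in V_{2\ell}}w(v)\xi(v).
\end{equation}
Let $P=[v]\setminus\{p\}$ and $J=(G^p_{PP})^{-1}$. By Cramer's rule, $w(v)=\pm1/\det J$. Neither $J-\diag(W|_P)$ nor $\xi(v)$ depends on $W|_{P\cap Y}$.

Let $\Omega_v$ be the event that $J$ can be written as a perturbed chain with at most $\ell/10$ sites of $P\cap Y$ not good. It contains $\Omega$, and it is a condition on $J-\diag(W|_P)$ alone. Apply Lemma~\ref{l:chain}(b) on $\Omega_v$. Off $\Omega$, use that \eqref{e:saw} has at most $N$ terms, each at most $L^{O(L)}$. We obtain
\begin{equation}\label{e:meanabs}
|\E_Y(G^py)(o)|\le Ce^{-\ell K^{-C}}\,\E_Y\Big[1_\Omega\sum_{v\in V_{2\ell}}|w(v)\xi(v)|\Big]+L^{O(L)}\PP_Y(\Omega^c).
\end{equation}
It remains to bound $w$ and $\xi$ in $\ell^2(V_{2\ell})$, on $\Omega$.

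\smallskip
\textbf{Step 2: The weights $w$.}
By \eqref{e:schur}, with $u,u'$ running over the children of $v$,
\begin{equation}\label{e:grec}
g_v^{-1}=W_v-z-\sum_ug_u-e_v,\qquad e_v=\sum_{u\ne u'}G^{[u]}(u,u').
\end{equation}
By Lemma~\ref{l:del}, $|e_v|\le L^{O(1)}\Lambda\le\eta$. So $\Im g_v\ge|g_v|^2\sum_u\Im g_u$, and $\sum_{v\in V_n}|w(v)|^2\Im g_v\le\Im g_o$. Thus $\|w\|_{\ell^2(V_n)}\le L^{O(1)}$ for $n\le2\ell$.

\smallskip
\textbf{Step 3: The amplitudes $\xi$.}
The difficulty is that each $\xi(v)$ refers to a different deleted path. Put $k_v=G^{[v]}\delta_v/g_v$, so that $\|k_v\|\le L^{O(1)}$. Deleting the ancestors of $u$ one at a time with \eqref{e:del} gives
\[
(G^py)(u)=\xi(u)+\sum_{v\prec u}k_v(u)\xi(v).
\]
For $u\ne o$ with parent $u^-$, put $(\nabla h)(u)=h(u)+g_uh(u^-)$. Since $k_v(v)=1$,
\begin{equation}\label{e:volt}
(\nabla G^py)(u)=\xi(u)+\sum_{v\prec u}(\nabla k_v)(u)\xi(v).
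\end{equation}
If $v\prec u$, then $(H-z)k_v=0$ outside $[u]$, so $k_v(u)=-(G^{[u]}\cA1_{[u]}k_v)(u)$. The diagonal entry of $G^{[u]}$ contributes $-g_uk_v(u^-)$, and the other entries are small by Lemma~\ref{l:del}. Hence $|(\nabla k_v)(u)|\le e^{-\sqrt L}$. We also have $\|\nabla k_v\|\le L^{O(1)}$.

Distinct vertices of one generation have disjoint sets of descendants. So \eqref{e:volt} gives, for $\Xi_n=\|\xi\|_{\ell^2(V_n)}$,
\[
\Xi_n\le L^{O(1)}+\sum_{m=1}^n\min\big(L^{O(1)},d^me^{-\sqrt L}\big)\,\Xi_{n-m}.
\]
After multiplication by $\exp(-mL^{-1/4})$, the kernel has sum at most $1/2$; to see this, split the sum at $m=\sqrt L/(2\log d)$. Therefore $\Xi_{2\ell}\le L^{O(1)}\exp(CL^{3/4})$. Together with Step 2, \eqref{e:meanabs} and the Cauchy--Schwarz inequality, this proves (b).

\smallskip
\textbf{Step 4: Proof of (c).}
Define $\hat g_v$ and $\hat w(v)$ in the same way in $\mathbb T_b$. They satisfy \eqref{e:grec} with $e_v=0$, so
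\[
g_v-\hat g_v=g_v\hat g_v\Big(e_v+\sum_u(g_u-\hat g_u)\Big).
\]
Iterating and using Step 2, we find
\[
\zeta_b-\hat\zeta_b=\sum_{v\in V_{2\ell}}w(v)\hat w(v)(g_v-\hat g_v)+R ,
\]
where $|R|\le L^{O(1)}\Lambda$ on $\Omega$ and $|R|\le L^{O(L)}$ always. The factor $g_v-\hat g_v$ does not depend on $W|_P$ and is at most $2/\eta$. Argue as in Step 1, now with the product of two determinants, and use $\sum|w\hat w|\le L^{O(1)}$.
\end{proof}

\section{The local law below the logarithmic scale}\label{s:local}

Let $h_0>0$ be a small constant and $\cD=I+i[L^{-A},h_0]$. This section does not use \textbf{(EXP)}.

\begin{prp}\label{p:local}
The quantities $\Lambda$, $\Delta$ and $\Theta$ are negligible, uniformly in $z\in\cD$.
\end{prp}

\begin{proof}
Fix a small $\varepsilon$ and take $\ell=r$ in Section~\ref{s:paths}. Put $h_k=(3/4)^kh_0$. Choose intervals $I_1\supset I^0\supset I^1\supset\dots\supset I$, with $I^{k+1}$ at distance at least $C_0h_k$ from the complement of $I^k$. Here $C_0$ is an absolute constant fixed below, and the choice is possible if $h_0$ is small. Let $\cD_k=I^k+i[h_k,h_0]$. For numbers $\delta_k\ge\rho$ to be defined, put
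\[
\pi_k=\PP\Big(\sup_{\cD_k}(\Lambda+\Delta+\Theta)>\delta_k\Big).
\]
When $\Im z=h_0$, the function $(x-z)^{-1}$ is approximated on the spectra, within $Ce^{-cr}$, by a polynomial of degree less than $r$. So $\Lambda+\Delta+\Theta\le Ce^{-cr}$ there, and we may take $\delta_0=\rho$ with $\pi_0=0$. We claim that, as long as $h_k\ge L^{-A}$ and $\delta_k\le\rho^{1/2}$, we can take
\begin{equation}\label{e:step}
\delta_{k+1}=L^{O(1)}\delta_k,\qquad\pi_{k+1}\le L^{O(L)}\pi_k',\quad\text{where }\pi_k'=\pi_k+e^{-cL^{1+\varepsilon}},
\end{equation}
with implied constants independent of $k$. After $O(\log L)$ steps we reach $h_k\le L^{-A}$, still with $\delta_k\le\rho^{1/2}$ and $\pi_k\le\exp(-L^{1+\varepsilon/2})$. Since $\varepsilon$ is arbitrary, this will prove the proposition.

\smallskip
\textbf{Step 1: Interpolation.}
Let $z\in I^{k+1}+i[h_{k+1},h_k)$. Consider the rectangle
\[
|\Re z'-\Re z|\le C_0h_k,\qquad h_k/4\le\Im z'\le h_k .
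\]
In the infinite strip, the top side has harmonic measure at least $2/3$ from $z$. So for large $C_0$, the top side of the rectangle contains a set of harmonic measure exactly $1/2$. Let $\omega$ be the normalized harmonic measure on the rest of the boundary. If $f$ is holomorphic and $|f|\le\delta_k$ on the top side, then subharmonicity of $\log|f|$ and Jensen's inequality give
\[
|f(z)|^4\le\delta_k^2\int|f|^2\,d\omega .
\]
Apply this to the functions which define $\Lambda$, $\Delta$ and $\Theta$, and use $\sum_v|G(u,v)|^2\le L^{O(1)}$ on the rectangle. Outside an event of probability $\pi_k$, we get at the point $z$
\begin{equation}\label{e:interp}
\Lambda+\Delta\le L^{O(1)}\delta_k^{1/2},\qquad
\max_u\sum_{v:\,\dist(u,v)\ge r}|G(u,v)|^4\le L^{O(1)}\delta_k^2 .
\end{equation}
By \eqref{e:Omega}, $\PP(\Omega^c)\le\pi_k'$. Call an event \emph{rare} if its probability is at most $L^{O(L)}\pi'_k$. By Markov's inequality, the terms $L^{O(L)}\PP_Y(\Omega^c)$ in Proposition~\ref{p:mean} are at most $\rho$ outside a rare event.

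\smallskip
\textbf{Step 2: Recovering the exponent.}
Let $b=(p,o)$, let $x\notin\cC_b(3r)$, and let $Y$ be as in Proposition~\ref{p:mean}. Every $v\in Y$ is at distance at least $r$ from each of $o$, $p$ and $x$. By \eqref{e:del} and \eqref{e:interp}, both $G^p(o,\cdot)$ and $G^p(\cdot,x)$ have $\ell^4(Y)$ norm at most $L^{O(1)}\delta_k^{1/2}$. By \eqref{e:rank}, the function $F=G^p(o,x)$ therefore satisfies
\[
\sum_{v\in Y}(\osc_vF)^2\le L^{O(1)}\sum_{v\in Y}|G^p(o,v)|^2|G^p(v,x)|^2\le L^{O(1)}\delta_k^2 .
\]
Lemma~\ref{l:conc} bounds $F-\E_YF$, and Proposition~\ref{p:mean}(b) with $y=\delta_x$ bounds $\E_YF$. So $\Lambda\le L^{O(1)}\delta_k$ outside a rare event. The same bound for $\Theta$ follows from Proposition~\ref{p:mean}(a).

For $F=\zeta_b-\hat\zeta_b$, the sum of the squared oscillations is at most
\[
L^{O(1)}\sum_{v\in Y}\big(|G^p(o,v)|^4+|\hat G_b(o,v)|^4\big)\le L^{O(1)}\delta_k^2,
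\]
by \eqref{e:interp} and Proposition~\ref{p:mean}(a). By Markov's inequality and the bound just proved, $\E_Y\Lambda\le L^{O(1)}\delta_k$ outside a rare event. Lemma~\ref{l:conc} and Proposition~\ref{p:mean}(c) now give $\Delta\le L^{O(1)}\delta_k$ outside a rare event. A union bound over a net of values of $z$ proves \eqref{e:step}.
\end{proof}

\begin{cor}\label{c:iso}
Let $z\in\cD$, let $\varepsilon$ be small, and let $\ell=\lceil L^{1-\varepsilon}\rceil$. For $y$ as in Proposition~\ref{p:mean}(b), we have $|(G^py)(o)|\le L^{O(1)}\exp(-L^{1-C_*\varepsilon})$ w.o.p.
\end{cor}

\begin{proof}
Now $\Omega$ holds w.o.p., so Proposition~\ref{p:mean}(b) bounds the mean over $Y$. By \eqref{e:rank}, the sum of the squared oscillations is at most $L^{O(1)}\max_{v\in Y}|G^p(o,v)|^2$. Apply Proposition~\ref{p:mean}(a) and Lemma~\ref{l:conc}.
\end{proof}

Let $\cB$ be the non-backtracking operator, $(\cB h)(b)=\sum_{b\to b'}h(b')$, where $b\to b'$ means $o_{b'}=t_b$ and $b'\ne\hat b$. By \eqref{e:schur}, Lemma~\ref{l:del} and Proposition~\ref{p:local},
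\begin{equation}\label{e:rec}
\zeta_b^{-1}\approx W_{t_b}-z-(\cB\zeta)(b),\qquad G(v,v)\approx\Gamma_v:=\Big(W_v-z-\sum_{o_b=v}\zeta_b\Big)^{-1}.
\end{equation}
Taking $s=L^{2/\kappa}$ in \eqref{e:tail}, we also get, w.o.p.\ and uniformly on $\cD$,
\begin{equation}\label{e:apriori}
|\zeta_b|+\frac1{\Im\zeta_b}+|G(v,v)|+\frac1{\Im G(v,v)}\le L^C .
\end{equation}
It is important that this exponent does not depend on $A$.

\section{Products of resolvents}\label{s:words}

Let $a$ be an observable, not necessarily centred. Let $z_1,z_2,z_3$ lie in $\cD$ or in its complex conjugate, and write $G_j$ for the resolvent at $z_j$.

\begin{lem}\label{l:words}
Let $o\ne o'$ be neighbours of $p$, and let $m\le3$. Then $(G^p_ma\cdots aG^p_1)(o,o')$ is negligible.
\end{lem}

\begin{proof}
Put $b=(p,o)$, $\varphi_1=G_1^p\delta_{o'}$ and $\varphi_m=G^p_ma\varphi_{m-1}$. We show by induction on $m$ that, for every $\varepsilon>0$, the norm of $\varphi_m$ on $T=\cC_b(\lfloor L^{1-\varepsilon}\rfloor)$ is at most $\exp(-L^{1-\varepsilon})$ w.o.p.

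Choose a small $\varepsilon_1<\varepsilon/C_*$. Put $\ell=\lceil L^{1-\varepsilon_1}\rceil$, $\rho=\exp(-L^{1-C_*\varepsilon_1})$ and $U=\cC_b(4\ell)$. We first find a vector $y$ of norm $L^{O(1)}$, which vanishes on $U$ and does not depend on $W|_U$, such that w.o.p.
\[
\|\varphi_m-G_m^py\|\le L^{O(1)}\rho .
\]
For $m=1$ take $y=\delta_{o'}$. For $m>1$, let $\varphi_j'$ be computed with the potential set to zero on $U$. By the induction hypothesis with $\varepsilon_1/2$, each $\varphi_j$ with $j<m$ has norm at most $\rho$ on $\cC_b(4\ell+1)$. The resolvent identity gives
\[
\|\varphi_j-\varphi_j'\|\le L^{O(1)}\big(\|\varphi_{j-1}-\varphi'_{j-1}\|+\|1_U\varphi_j\|\big),
\]
where the first term is absent for $j=1$. So $y=1_{U^c}a\varphi'_{m-1}$ will do.

Let $(s,u)$ be an edge from $T$ to the next generation. Then $\cC_{(s,u)}(2\ell)\subset U$, so Corollary~\ref{c:iso} gives $|(G^s_my)(u)|\le L^{O(1)}\rho$. With $S=T\cup\{p\}$, Lemma~\ref{l:del} gives $|(G^S_my)(u)|\le L^{O(1)}|S|\rho$. By \eqref{e:schur}, the norm of $G^p_my$ on $T$ is at most $L^{O(1)}|S|^2\rho$. Since $|S|\le\exp(CL^{1-\varepsilon})$ and $C_*\varepsilon_1<\varepsilon$, this completes the induction.
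\end{proof}

The products can be collected into one resolvent. Let $\mathbf n$ be the $3\times3$ matrix with ones in positions $(1,2)$ and $(2,3)$ and zeros elsewhere. Put $\mathbf z=\diag(z_1,z_2,z_3)$ and
\[
\mathbf G=(H\otimes1-1\otimes\mathbf z-a\otimes\mathbf n)^{-1}.
\]
This matrix is block upper triangular. Its blocks are $G_j$, $G_1aG_2$, $G_2aG_3$ and $G_1aG_2aG_3$. Define $\bz_b=\mathbf G^{o_b}(t_b,t_b)$ and $\mathbf p_b=1-a_b\mathbf n$.

By Lemma~\ref{l:words}, $\mathbf G^v(u,u')\approx0$ for distinct neighbours $u,u'$ of $v$. The triangular matrices $\bz_b$ and their inverses are bounded by $L^{O(1)}$. So the block versions of \eqref{e:del} and \eqref{e:schur} give
\begin{equation}\label{e:block}
\bz_b^{-1}\approx W_{t_b}-\mathbf z-a_{t_b}\mathbf n-\sum_{b\to b'}\mathbf p_{b'}\bz_{b'}\mathbf p_{b'} .
\end{equation}
The same formula holds for $\mathbf G(v,v)^{-1}$, with the sum taken over all edges leaving $v$. Write $\zeta^{(j)}=\zeta(z_j)$ and $\zeta^{(ij)}$ for the entries of $\bz$. Inverting \eqref{e:block}, we get for $i<j$
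\begin{equation}\label{e:lin}
\zeta^{(ij)}\approx\zeta^{(i)}\zeta^{(j)}\big(\cB\zeta^{(ij)}+f^{(ij)}\big),
\end{equation}
where
\begin{equation}\label{e:source}
\begin{gathered}
f_b^{(j,j+1)}=a_{t_b}-\sum_{b\to b'}a_{b'}\big(\zeta^{(j)}_{b'}+\zeta^{(j+1)}_{b'}\big),\\
\|f^{(13)}\|_\infty\le L^C\big(1+\|\zeta^{(12)}\|_\infty\big)\big(1+\|\zeta^{(23)}\|_\infty\big).
\end{gathered}
\end{equation}

\section{Spectral gaps and contraction}\label{s:gap}

All statements in this section hold w.o.p., and $\|\cdot\|_\infty$ also denotes the operator norm on $\ell^\infty(B)$.

\subsection{The transfer operator}
Put $s=\cB\Im\zeta$. Taking imaginary parts in \eqref{e:rec} and using \eqref{e:apriori} gives
\begin{equation}\label{e:current}
1-L^C\eta\le\frac{|\zeta_b|^2s_b}{\Im\zeta_b}\le1-L^{-C}\eta .
\end{equation}
Let $\eta_{ij}=\max(|\Im z_i|,|\Im z_j|)$. By \eqref{e:current} and the Cauchy--Schwarz inequality, the function $h=|\Im\zeta^{(i)}\Im\zeta^{(j)}|^{1/2}$ satisfies $|\zeta^{(i)}\zeta^{(j)}|\,\cB h\le(1-L^{-C}\eta_{ij})h$. Hence
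\begin{equation}\label{e:max}
\|(1-\zeta^{(i)}\zeta^{(j)}\cB)^{-1}\|_\infty\le L^C/\eta_{ij}.
\end{equation}

To do better we use, as in \cite{AS2,AISW}, the stochastic kernel $\cS(b,b')=1_{b\to b'}\Im\zeta_{b'}/s_b$ and the measure
\[
\mu(b)=|\Gamma_{t_b}|^2\,\Im\zeta_{\hat b}\,s_b\in[L^{-C},L^C].
\]
Directly from the definitions, $(\mu\cS)(b)=\mu(\hat b)$. By \eqref{e:rec} and \eqref{e:current}, $\mu(b)$ equals the symmetric expression $\Im\zeta_b\Im\zeta_{\hat b}/|1-\zeta_b\zeta_{\hat b}|^2$ up to a factor $1+O(L^C\eta)$. Thus
\begin{equation}\label{e:stat}
\mu\cS=(1+O(L^C\eta))\,\mu .
\end{equation}

\begin{lem}\label{l:gap}
There is a constant $C_1$ such that the following holds for $z\in\cD$ with $\eta\le L^{-C_1}$.
\begin{enumerate}[\rm(a)]
\item $\|(1-\zeta^2\cB)^{-1}\|_\infty\le L^C$.
\item Let $a$ be centred and $f_b=a_{t_b}-2\sum_{b\to b'}a_{b'}\Re\zeta_{b'}$. There is $\varphi$ with $\|\varphi\|_\infty\le L^C$ and $\|\varphi-|\zeta|^2(\cB\varphi+f)\|_\infty\le L^C\eta$.
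\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1: Two laws of large numbers.}
Each $W_v$ influences $O(N^{3/10})$ of the variables $\hat\zeta_b$, and the fresh potentials of $\mathbb T_b$ influence only one. Consider a sum over the vertices or edges, each term being bounded by $L^{O(1)}$ and depending only on the incident $W_v$ and $\hat\zeta_b$. By McDiarmid's inequality, such a sum is within $N^{9/10}$ of its mean w.o.p. We use this twice, after replacing $\zeta$ by $\hat\zeta$ with Proposition~\ref{p:local}.

First, let $u_b=\zeta_b^2/|\zeta_b|^2$. We claim that
\begin{equation}\label{e:frus}
|1-u_bu_{\hat b}|\ge c\quad\text{for at least $cN$ edges.}
\end{equation}
Indeed, $\hat\zeta_b=(W_{t_b}-\sigma)^{-1}$, where $\sigma$ and $\hat\zeta_{\hat b}$ do not depend on $W_{t_b}$. By \eqref{e:tail}, $|\sigma|+1/\Im\sigma\le C$ with probability at least $1/2$. In that case $\arg\hat\zeta_b$ has a bounded conditional density. So each edge has the required property with probability at least $c$.

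Second, $\sum_b\mu(b)f_b/s_b$ has the form $\sum_va_vX_v+\sum_ba_bX_b$. After the replacement, the law of $X_v$ does not depend on $v$, and that of $X_b$ does not depend on $b$. Since $a$ is centred,
\begin{equation}\label{e:cent}
\frac1N\sum_b\mu(b)f_b/s_b\approx0 .
\end{equation}

\smallskip
\textbf{Step 2: Poincar\'e inequalities.}
Let $\tau$ be either the function $u$ or the constant $1$. Put
\[
\cE_\tau(h)=\sum_{b\to b'}|h(b)-\tau_bh(b')|^2 ,
\]
and let $F(v)$ be the mean of $h$ over the edges leaving $v$. Since $d\ge3$, any two such edges have a common predecessor. Hence
\[
\sum_b|h(b)-F(o_b)|^2+\sum_b|F(o_b)-\tau_bF(t_b)|^2\le C\cE_\tau(h).
\]
For $\tau=1$, \textbf{(EXP)} gives $\min_{\alpha\in\mathbb C}\|h-\alpha\|^2\le C\cE_1(h)$.

For $\tau=u$, \textbf{(EXP)} applied to $|F|$ gives $\||F|-m\|^2\le C\cE_u(h)$ for some constant $m$. Combining the terms of $b$ and $\hat b$ gives
\[
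\sum_b|1-u_bu_{\hat b}|^2|F(o_b)|^2\le C\cE_u(h).
\]
By \eqref{e:frus} it follows that $Nm^2\le C\cE_u(h)$, and so $\|h\|^2\le C\cE_u(h)$.

\smallskip
\textbf{Step 3: From $\ell^2$ to $\ell^\infty$.}
Put $\cL_\tau=(1+\tau\cS)/2$. By Jensen's inequality, the parallelogram law and \eqref{e:stat},
\[
\|\cL_\tau h\|^2_{\ell^2(\mu)}\le(1+L^C\eta)\|h\|^2_{\ell^2(\mu)}-L^{-C}\cE_\tau(h).
\]
Take $C_1$ large. Then $\cL_u$ contracts $\ell^2(\mu)$ by a factor $1-L^{-C}$, and $\cL_1$ does the same modulo constants. Passing to $\ell^\infty$ costs a factor $L^C\sqrt N$. So for some $n\le L^C$, the operator $\cL_u^n$ has norm at most $1/2$ on $\ell^\infty$, and $\cL_1^n$ has norm at most $1/2$ on $\ell^\infty$ modulo constants. On these spaces $\cL_u$ and $\cL_1$ have norm at most $1$. Therefore $1-u\cS$ and $1-\cS$ have inverses of norm at most $4n$ there.

By \eqref{e:current}, conjugating $\zeta^2\cB$ by $\Im\zeta$ gives $u\cS+O(L^C\eta)$. This proves (a).

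For (b), solve $(1-\cS)h=f/s-\alpha$ with $\alpha$ constant and $\|h\|_\infty\le L^C$. Integrate against $\mu$; by \eqref{e:stat} and \eqref{e:cent}, $|\alpha|\le L^C\eta$. Now take $\varphi=h\Im\zeta$ and use \eqref{e:current}.
\end{proof}

\subsection{Waves emitted from one vertex}

\begin{prp}\label{p:source}
There is a constant $C_2$ with the following property. Let $a$ be centred, let $\lambda\in I$, and let $L^{-A}\le\eta\le\eta_0\le L^{-C_2}$. Let $G$ and $G_0$ be the resolvents at $z=\lambda+i\eta$ and $z_0=\lambda+i\eta_0$. Then w.o.p., for all $x\in V$,
\[
|G(x,x)-G_0(x,x)|\le L^C\eta_0,\qquad\|\eta_0G_0aG\delta_x\|^2\le L^C\eta_0/\eta .
\]
\end{prp}

\begin{proof}
First use \eqref{e:lin} with $z_1=z_2$ and with the identity as observable. Then $\zeta^{(12)}=\partial_z\zeta$ and $f^{(12)}=1$, so Lemma~\ref{l:gap}(a) gives $\|\partial_z\zeta\|_\infty\le L^C$. Hence
\begin{equation}\label{e:lip}
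\|\zeta(z)-\zeta(z_0)\|_\infty\le L^C\eta_0,
\end{equation}
and the first bound follows from \eqref{e:rec}.

Now take the given observable $a$ and $(z_1,z_2,z_3)=(\bar z,z_0,z)$. We solve the three equations \eqref{e:lin} in turn.

By \eqref{e:lip}, the operator in the equation for $\zeta^{(23)}$ is within $L^C\eta_0$ of the one in Lemma~\ref{l:gap}(a). So $\|\zeta^{(23)}\|_\infty\le L^C$.

By \eqref{e:lip} again, the function $\varphi$ of Lemma~\ref{l:gap}(b) at $z_0$ solves the equation for $\zeta^{(12)}$ up to an error $L^C\eta_0$. By \eqref{e:max}, $\|\zeta^{(12)}\|_\infty\le L^C$.

Finally, \eqref{e:source} and \eqref{e:max} give $\|\zeta^{(13)}\|_\infty\le L^C/\eta$. By the version of \eqref{e:block} for $\mathbf G(x,x)$,
\[
|(G^*aG_0aG)(x,x)|\le L^C/\eta .
\]
The imaginary part of this entry equals $\eta_0\|G_0aG\delta_x\|^2$.
\end{proof}

\section{End of the proof}\label{s:end}

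We prove Theorem~\ref{t:quasi}. Let $R$ be a large number and put
\[
\eta_0=L^{-R},\qquad\sigma=\eta_0^3,\qquad\eta=\sigma^2\eta_0^{1/2}.
\]
We use the previous sections with $A=7R$; the constants $C$ do not depend on $R$. Let $\Omega_1$ be the event, of overwhelming probability, on which \eqref{e:apriori} and Proposition~\ref{p:source} hold.

Cut the support of $\nu$ into intervals of lengths between $\sigma/2$ and $\sigma$. Let $\E'$ and $\PP'$ denote conditioning on the interval containing each $W_x$. Write $W=W'+\xi$ with $W'=\E'W$. Under $\PP'$ the $\xi_x$ are independent and centred. They satisfy $|\xi_x|\le\sigma$ and, by \textbf{(Data)}, $v_x:=\E'\xi_x^2\ge c\sigma^2$. Put
\[
H'=\cA+W',\qquad G_0'=(H'-z_0)^{-1},\qquad\Pi=\eta_0G'_0a .
\]
The matrix $\Pi$ is bounded and does not depend on $\xi$. We have $\|G_0'-G_0\|\le\sigma/\eta_0^2=\eta_0$ and $\|G\delta_x\|^2=\Im G(x,x)/\eta$. Moreover $\Pi^*\Pi$ is a real matrix, and $G^*$ is the complex conjugate of $G$. So on $\Omega_1$, for all $x$,
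\begin{equation}\label{e:input}
|G(x,x)-G_0'(x,x)|\le L^C\eta_0,\qquad\|\Pi G\delta_x\|^2=\|\Pi G^*\delta_x\|^2\le L^C\eta_0/\eta .
\end{equation}
We shall bound the norm of $X=\eta\,\Pi(\Im G)\Pi^*$.

\smallskip
\textbf{Step 1: The mean.}
Let $G^{\circ}$ be the resolvent at $z$ with $\xi_x$ replaced by $0$, and put $g_x=G^\circ(x,x)$. Then $G(x,\cdot)=G^\circ(x,\cdot)-\xi_xg_xG(x,\cdot)$. Using this identity twice, we get
\[
\E'[\xi G]=\E'[\omega G],\qquad\omega_x=-v_xg_x+(\xi_x^2-v_x)\xi_xg_x^2,
\]
where $\xi$ and $\omega$ are viewed as diagonal matrices. Put $Z=\diag(v_xG_0'(x,x))$. Since $(H'+\xi-z)G=1$,
\[
(H'-z-Z)\,\E'G=1-\E'[(\omega+Z)G].
\]
On $\Omega_1$ we have $g_x=G(x,x)+O(L^C\sigma)$. So \eqref{e:input} gives $\|\omega+Z\|\le L^C\sigma^2\eta_0$ and $\Im Z\ge L^{-C}\sigma^2$. Off $\Omega_1$ we have $\|(\omega+Z)G\|\le L^{O(1)}$, and $\PP'(\Omega_1^c)\le N^{-1}$ w.o.p. Therefore, w.o.p.,
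\begin{equation}\label{e:meanX}
\|\E'X\|\le C\eta\|\E'G\|\le L^C(\eta/\sigma^2+\eta_0)\le L^C\eta_0^{1/2}.
\end{equation}

\smallskip
\textbf{Step 2: The fluctuation.}
We use the matrix Efron--Stein inequality \cite[Theorem 4.2]{PMT}. Let $X$ be a bounded Hermitian matrix function of independent variables, and let $X^{(x)}$ be obtained by resampling the variable $x$. Let $\mathbf V=\frac12\sum_x\tilde\E(X-X^{(x)})^2$, where $\tilde\E$ integrates over the resampled variable. Then for every integer $p\ge1$,
\[
\E\operatorname{tr}(X-\E X)^{2p}\le(4p-2)^p\,\E\operatorname{tr}\mathbf V^p .
\]
We apply this under $\PP'$. By \eqref{e:rank},
\[
X-X^{(x)}=\eta\Im(\theta\,\phi_x\chi_x^*),\qquad\phi_x=\Pi G\delta_x,\quad\chi_x=\Pi G^*\delta_x,
\]
and $|\theta|\le2\sigma$ on $\Omega_1$. For any square matrix $T$ we have $(\Im T)^2\le(TT^*+T^*T)/2$. Both $\sum_x\phi_x\phi_x^*$ and $\sum_x\chi_x\chi_x^*$ have norm at most $C\eta^{-2}$. So on $\Omega_1$, by \eqref{e:input},
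\[
\|\mathbf V\|\le C\sigma^2\max_x\|\phi_x\|^2\le L^C\sigma^2\eta_0/\eta=L^C\eta_0^{1/2}.
\]
Off $\Omega_1$, the same computation gives $\|\mathbf V\|\le L^{O(1)}$.

Take $p=\lceil(D+2)L\rceil$. Then $L^{O(p)}\PP(\Omega_1^c)\le1$ for large $N$, so $\E\operatorname{tr}\mathbf V^p\le2N(L^C\eta_0^{1/2})^p$. By Markov's inequality and \eqref{e:meanX}, with probability at least $1-N^{-D}$,
\begin{equation}\label{e:X}
\|X\|\le L^C\eta_0^{1/4}.
\end{equation}

\smallskip
\textbf{Step 3: Quasimodes.}
Let $\|\psi\|=1$ and $\|(H-\lambda)\psi\|\le\eta\eta_0$. The matrix
\[
P=\eta\Im G=\frac{\eta^2}{(H-\lambda)^2+\eta^2}
\]
satisfies $P^2\le P$ and $\|P\psi-\psi\|\le\eta_0$. Hence
\[
\|\Pi\psi\|\le\|\Pi P\|+C\eta_0\le\|X\|^{1/2}+C\eta_0 .
\]
On the other hand $(H'-\bar z_0)\psi=i\eta_0\psi+O(\sigma)$, so $\eta_0(G_0')^*\psi=-i\psi+O(\eta_0^2)$. It follows from \eqref{e:X} that
\[
|\langle\psi,a\psi\rangle|\le|\langle\psi,\Pi\psi\rangle|+C\eta_0^2\le L^C\eta_0^{1/8}=L^{C-R/8}.
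\]
Since $C$ does not depend on $R$, this is at most $L^{-M}$ once $R$ is large. Theorem~\ref{t:quasi} follows, with $M'=8R$. \qed

\appendix
\section{Green functions on the infinite tree}\label{s:tree}

On the rooted tree, $\hat\zeta=(W-z-S)^{-1}$, where $S=\sum_{i=1}^q\hat\zeta_i$ is a sum of independent copies of $\hat\zeta$. The next lemma is in the spirit of the moment bounds of Aizenman and Warzel \cite{AW}.

\begin{lem}\label{l:tail}
Let $\Im z>0$ and suppose that $\PP(\Im\hat\zeta(z)<t)\le1/(10q)$. Then \eqref{e:tail} holds, with constants depending only on $q$, $t$ and upper bounds for $|z|$ and $|W|$.
\end{lem}

\begin{proof}
Since $\gamma(\zeta)=\gamma(-1/\zeta)$, we have $\gamma(\hat\zeta)\le C(1+|S|^2)/\Im S$. Let $S_i=\sum_j\hat\zeta_{ij}$ be the sum over the children of $i$. Then $|\hat\zeta_i|^2\le\Im\hat\zeta_i/\Im S_i$, so $|S|^2\le q\,\Im S\,\max_i(1/\Im S_i)$. Therefore, for some $C'>1$,
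\[
\gamma(\hat\zeta)\le C'\max\Big(\min_i\frac1{\Im\hat\zeta_i},\ \max_i\min_j\frac1{\Im\hat\zeta_{ij}}\Big).
\]
Put $F(s)=(q+1)\PP(\gamma(\hat\zeta)>s)$. The hypothesis gives $F(C'/t)\le(q+1)^2/(10q)^2<e^{-1}$. Since $1/\Im\zeta\le\gamma(\zeta)$ and $q\ge2$, the same inequality gives $F(C's)\le F(s)^2$. Iterating proves \eqref{e:tail} with $\kappa=\log2/\log C'$.
\end{proof}

The stability of the absolutely continuous spectrum at weak disorder was proved in \cite{Kl}, and again in \cite{ASW,FHS}. The proof below gives the uniformity we need. It uses the convex function of \cite{FHS}.

\begin{prp}\label{p:weak}
Let $W$ be bounded and $\overline{I_1}\subset(-2\sqrt q,2\sqrt q)$. There are $t,\epsilon_0>0$ such that \emph{\textbf{(Green)}} holds with this $t$ for the potential $\epsilon W$, whenever $|\epsilon|\le\epsilon_0$.
\end{prp}

\begin{proof}
Let $m(z)$ be the unique solution of $m=-1/(z+qm)$ in the upper half-plane. Choose $t\le1$ with $\Im m\ge2t$ on $\overline{I_1}+i[0,1]$. Put
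\[
h(\epsilon,z)=\E\min(1,|\hat\zeta-m|).
\]
The inequality $h\le t/(10q)$ implies the one in \textbf{(Green)}, so it suffices to prove it for small $\epsilon$.

For fixed $z$, the function $h$ is continuous in $\epsilon$ and vanishes at $\epsilon=0$. So if the claim fails, there are $\epsilon_n\to0$ and $z_n\to z$ with $h(\epsilon_n,z_n)=t/(10q)$. By Lemma~\ref{l:tail}, the corresponding laws are tight in the open upper half-plane. Let $\zeta$ be distributed according to a limit point. Then $\E\gamma(\zeta)<\infty$, and $\zeta$ has the law of $-1/(z+\sum_i\zeta_i)$ for independent copies $\zeta_i$.

The function $\gamma_m(\zeta)=|\zeta-m|^2/\Im\zeta$ is strictly convex, and it increases with the hyperbolic distance to $m$. The map $\zeta\mapsto-1/(z+q\zeta)$ preserves the half-plane and fixes $m$. By the Schwarz--Pick lemma and convexity,
\[
\E\gamma_m(\zeta)\le\E\gamma_m\Big(\frac1q\sum_i\zeta_i\Big)\le\E\gamma_m(\zeta).
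\]
So the independent variables $\zeta_i$ are almost surely equal. Thus $\zeta$ is constant, and equal to $m$. This contradicts $h(\epsilon_n,z_n)=t/(10q)$.
\end{proof}

\end{document}
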